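\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\title{A Bourgain--Chang Theorem over Finite Fields of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $b\ge 1$ and every sufficiently large prime $p$ there are constants $k$ and $C$ with the following property. If $q=p^m$ with $m$ prime, and $A\subseteq\F_q$ satisfies $C\le |A|\le q^{1/(2b^2)}$, then
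\[
\max\bigl\{\,|\underbrace{A+\dots+A}_{k}|,\ |\underbrace{A\cdots A}_{k}|\,\bigr\}>|A|^b .
\]
Bourgain and Chang proved the corresponding statement for sets of integers. As far as we know, no exponent $b\ge 2$ was previously available for subsets of a finite field whose cardinality is a fixed power of $q$. When $m$ is a prime power, we show that subfields of cardinality $|A|^{O(b^2)}$ are the only obstruction.

The main step is a lower bound for the product sets of a sparse subset of an $\F_p$-subspace. It is proved by the polynomial method, applied on a product of Galois conjugate varieties. The same bound shows that, for large primes $p$ and $m$, a subspace of cardinality $q^\alpha$ meets a multiplicative subgroup of cardinality $q^\beta$ in at most $q^{\alpha\beta+\eps}$ elements.
\end{abstract}

\section{Introduction}

\subsection{Overview}

For a finite set $A$ in a field, let $hA$ be the set of sums of $h$ elements of $A$, and let $A^{(k)}$ be the set of products of $k$ elements of $A$. Erd\H{o}s and Szemer\'edi~\cite{ES} asked how large one of these sets must be. Bourgain and Chang~\cite{BC} proved that for every $b$ there is a $k$ such that
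\begin{equation}\label{eq:BC}
\max\{|kA|,\ |A^{(k)}|\}>|A|^b
\end{equation}
for all sufficiently large finite sets of integers $A$. P\'alv\"olgyi and Zhelezov~\cite{PZ} found a shorter proof, and Mudgal~\cite{Mudgal} extended the theorem beyond the integers using the work of Gowers, Green, Manners, and Tao~\cite{GGMT1}. These proofs rely on unique factorisation or on bounds for unit equations. Neither tool is available in a finite field.

Over finite fields the known exponents are small. Bourgain, Katz, and Tao~\cite{BKT} obtained $b>1$ with $k=2$ in prime fields. In general finite fields, Li and Roche-Newton~\cite{LRN} obtained every $b<12/11$ for sets that are not concentrated near a subfield. Recently Lewko~\cite{LewkoST} and Miao and Xie~\cite{MX} proved the Szemer\'edi--Trotter theorem in $\F_p^2$. If one applies Elekes's argument~\cite{Elekes} to iterated sum and product sets, this gives \eqref{eq:BC} for every $b<3/2$, for subsets of $\F_p$ that are not too large.

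Arbitrarily large exponents are known when sums and products may be mixed~\cite{GK}, and when $A$ is so small that it can be lifted to characteristic zero~\cite{Grosu}. For sets whose cardinality is a fixed power of the order of the field, we are not aware of a proof of \eqref{eq:BC} with $b=2$, for any $k$.

Our starting point is the work of Murphy and Petridis~\cite{MP} on $(A-A)(A-A)$ in arbitrary finite fields. Refining a result of Bourgain and Glibichuk~\cite{BG}, they show that a set which fails to expand has a large intersection with a vector space. They then treat subsets of that vector space by a separate argument. Their first step needs the failure to be nearly extremal, and their second needs the subset to be fairly dense. We follow the same plan, but we allow growth of any polynomial order, and we handle subsets of a subspace $V$ whose cardinality is a small power of $|V|$.

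\subsection{Main result}

Throughout, $q=p^m$ with $p$ prime. We first take $m$ to be prime, so that $\F_p$ is the only proper subfield of $\F_q$.

\begin{thmalph}\label{thm:A}
Let $a,b\ge1$ and $0<\eps<1$. There exist $k$ and $p_0$, and for each prime $p\ge p_0$ there exist $h$ and $C$, such that the following holds. If $m$ is prime and $A\subseteq\F_{q}$ satisfies
\[
C\le |A|\le q^{(1-\eps)/(ab)},
\]
then
\[
|hA|>|A|^a\qquad\text{or}\qquad |A^{(k)}|>|A|^b .
\]
\end{thmalph}

Taking $a=b$ and replacing $h$ and $k$ by their maximum gives \eqref{eq:BC}.

\begin{remarks}
\begin{enumerate}
\item Fix $0<\alpha<1$ and $\eps>0$. For $p$, $k$, and the prime $m$ large enough, Theorem~\ref{thm:A} shows that $|A|\ge q^{\alpha}$ implies
\[
\max\{|kA|,|A^{(k)}|\}\ge q^{\sqrt\alpha-\eps}.
\]
Some upper bound on $|A|$ is needed in the theorem, since \eqref{eq:BC} forces $|A|<q^{1/b}$.

\item For $a=b\ge2$ and $|A|\le q^{1/(5b^2)}$, the proof gives $k=O(b^2)$ and $p_0=b^{O(b)}$. In a given large characteristic $p$ we therefore reach an exponent $b\gg\log p/\log\log p$.

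We do not prove that every exponent is attained in a single characteristic. Also, $h$ and $C$ depend on $p$, so the theorem says nothing about prime fields.

\item Theorem~\ref{thm:E} below is a version for every $m$. When $m$ is a prime power, it shows that \eqref{eq:BC} can fail only if $A$ is concentrated in a dilate of a subfield of cardinality $|A|^{O(b^2)}$. When $m$ has several prime factors, the subfield it produces may be much larger.

\item Extension fields of large degree are also the setting of Lewko's recent work on the Vinogradov system and two-source extractors~\cite{LewkoV}. That problem concerns sums of points on the moment curve. The use of the polynomial Freiman--Ruzsa theorem to reduce questions about extractors to questions about subspaces goes back to Ben-Sasson and Ron-Zewi~\cite{BSZ}. We make the same reduction in Section~\ref{sec:AE}.
\end{enumerate}
\end{remarks}

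\subsection{Proof outline and structure of the paper}

If $|hA|\le|A|^a$ and $h$ is large, then a large subset $X$ of $A$ lies in an $\F_p$-subspace $V$ of cardinality at most $p|A|^a$. We must show that the product sets of $X$ are large, although $|X|$ may be only about $|V|^{1/a}$. We attach an algebraic variety to $X$, show that products of its Galois conjugates have large dimension, and convert this dimension back into cardinality. The results we quote are collected in Section~\ref{sec:prelim}.

Let $\Omega$ be an algebraic closure of $\F_q$. Let $V\subseteq\F_q$ be an $\F_p$-subspace with basis $v_1,\dots,v_d$, and use this basis to identify $V$ with $\F_p^d\subseteq\Omega^d$. Define linear forms on $\Omega^d$ by
\[
\ell_i(z)=v_1^{p^i}z_1+\dots+v_d^{p^i}z_d\qquad(i\in\Z/m\Z).
\]
Then
\begin{equation}\label{eq:frob}
\ell_i(x)=x^{p^i}\qquad\text{for all }x\in V.
\end{equation}

By a \emph{variety} we mean an irreducible closed subset of $\Omega^d$. It is \emph{admissible} if no $\ell_i$ vanishes identically on it. By \eqref{eq:frob}, every variety that meets $V\setminus\{0\}$ is admissible.

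\subsubsection*{Section~\ref{sec:B}: From a set to a variety}

We need a quantitative way to say that a finite set is Zariski dense in a variety.

\begin{definition}
A probability measure $\mu$ with finite support in a variety $Y$ is \emph{$R$-spread on $Y$} if
\[
\sum_x\mu(x)\ord_x f\le\frac{\deg f}{R}
\]
for every polynomial $f$ that does not vanish identically on $Y$.
\end{definition}

For example, the uniform measure on a grid of side $R$ is $R$-spread on $\Omega^d$. This is the Schwartz--Zippel lemma with multiplicities, due to Dvir, Kopparty, Saraf, and Sudan~\cite{DKSS}.

For an admissible variety $Y$ and a divisor $n$ of $m$, let $r_n(Y)$ be the transcendence degree over $\Omega$ of the field generated by the functions $\ell_{i+n}/\ell_i$ on $Y$. It measures how far $Y$ is from lying in a dilate of $\F_{p^n}$.

\begin{thmalph}\label{thm:B}
Let $X\subseteq V\setminus\{0\}$, $n\mid m$, $M,s>0$, and $1\le R\le p$. Suppose that $|X\cap x\F_{p^n}|\le M$ for all $x\in\F_q$, and that
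\begin{equation}\label{eq:size}
|X|\ge 2MR^{d-s}(p+1)^s .
\end{equation}
Then there are an admissible variety $Y$ with $r_n(Y)\ge s$ and a probability measure on $X\cap Y$ that is $(R/2)$-spread on $Y$.
\end{thmalph}

We choose $Y$ by an extremal argument of the kind used for Seshadri constants~\cite[Chapter~5]{Laz} and in zero estimates~\cite{Phil}.

\subsubsection*{Section~\ref{sec:C}: Products of conjugate varieties}

Let $\sigma$ be the automorphism of $\Omega[z_1,\dots,z_d]$ that raises every coefficient to the power $p$. Write $\sigma Y$ for the variety whose ideal is the image under $\sigma$ of the ideal of $Y$. We call the varieties $\sigma^iY$ the \emph{conjugates} of $Y$.

For $N>0$, define
\[
n(N)=\operatorname{lcm}\{r: r\mid m,\ \varphi(r)<N\},\qquad F_N=\F_{p^{n(N)}},
\]
where $\varphi$ is Euler's function and the least common multiple of the empty set is $1$. If $m$ is prime and $N\le m-1$, then $F_N=\F_p$.

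\begin{thmalph}\label{thm:C}
Let $N,s>0$ and $k\ge1$, and let $Y$ be an admissible variety with $r_{n(N)}(Y)\ge s$. There are conjugates $Y_1,\dots,Y_k$ of $Y$ and a set $I\subseteq\Z/m\Z$ with
\[
|I|\ge N(1-e^{-ks/N})
\]
such that the polynomials
\[
L_i(z^{(1)},\dots,z^{(k)})=\ell_i(z^{(1)})\cdots\ell_i(z^{(k)})\qquad(i\in I)
\]
are algebraically independent as functions on $Y_1\times\dots\times Y_k$.
\end{thmalph}

This theorem is the source of the growth. Valuations turn it into a question about subspaces of $\Q^m$, as in the work of Bieri and Groves~\cite{BiGr}. Conjugation acts on $\Q^m$ by a cyclic shift, and over $\Q$ this shift has few invariant subspaces. We reach an invariant subspace by minimising a submodular function, as in Hamidoune's isoperimetric method~\cite{Ham}.

\subsubsection*{Section~\ref{sec:D}: Sparse subsets of a vector space}

The method of multiplicities~\cite{DKSS} combines Theorems~\ref{thm:B} and~\ref{thm:C} into an explicit inequality, valid for all $p$ and $m$.

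\begin{thmalph}\label{thm:D}
Let $X\subseteq\F_q^*$ lie in an $\F_p$-subspace of dimension at most $d$. Let $k\ge1$ be an integer, $M,N,s>0$, and $2k\le R\le p$. Suppose that $|X\cap xF_N|\le M$ for all $x\in\F_q$, and that \eqref{eq:size} holds. Then
\[
|X^{(k)}|\ge\Bigl(\frac{R}{2k}\Bigr)^{N(1-e^{-ks/N})}.
\]
\end{thmalph}

For $m$ prime and $p$ large, this says roughly that if $|X|=|V|^{\theta}$, then the product sets of $X$ keep growing until they have $q^{\theta}$ elements. The factor $2k$ is the reason we need $p$ to be large.

\subsubsection*{Structure of the rest of the paper}

In Section~\ref{sec:AE} we prove the following inverse theorem and deduce Theorem~\ref{thm:A} from it.

\begin{thmalph}\label{thm:E}
Let $a,b\ge1$, $0<\gamma<1$, and $B>ab/\gamma$. There exist $k$ and $p_0$, and for each prime $p\ge p_0$ there exist $h$ and $C$, such that the following holds for every $m$. If $A\subseteq\F_q$ satisfies
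\[
|A|\ge C,\qquad |hA|\le|A|^a,\qquad |A^{(k)}|\le|A|^b,
\]
and $N=B\log_p|A|$, then $|A\cap xF_N|>|A|^{1-\gamma}$ for some $x\in\F_q$.

Moreover, if $m$ is a prime power, then $|F_N|<|A|^{2B}$.
\end{thmalph}

Section~\ref{sec:F} contains further consequences of Theorem~\ref{thm:D}. The first concerns sets with few sums.

\begin{thmalph}\label{thm:F}
Let $k\ge2$ and $0<\eps<1$. For every prime $p\ge p_0(k,\eps)$ there is a constant $C$ such that the following holds. If $m$ is prime, $A\subseteq\F_q$, $|A|=q^\alpha$, and $|A+A|\le K|A|$, then
\[
|A^{(k)}|\ge(2K)^{-C}q^{(1-\eps)(1-e^{-k\alpha})}.
\]
In particular, if $|A|^k\le q^{\eps}$, then $|A^{(k)}|\ge(2K)^{-C}|A|^{(1-2\eps)k}$.
\end{thmalph}

The exponent $k$ in the last bound is best possible. In characteristic zero, results of this type are due to Elekes and Ruzsa~\cite{ER} for $k=2$, and to Chang~\cite{Chang} for bounded $K$.

It follows that a product of linear forms expands a set of cardinality $q^\alpha$ to one of cardinality $q^{1-\eps}$, however small $\alpha$ is.

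\begin{cor}\label{cor:prodsums}
Let $k\ge2$ and $0<\alpha,\eps<1$. For every prime $p\ge p_0(k,\eps)$ there exist $h$ and $c>0$ such that, if $m$ is prime and $A\subseteq\F_q$ has $|A|\ge q^\alpha$, then
\[
|(hA)^{(k)}|\ge c\,q^{1-e^{-k\alpha}-\eps}.
\]
\end{cor}

The last consequence is uniform in $p$.

\begin{cor}\label{cor:subgroup}
Let $0<\eps<1$, and let $p$ and $m$ be primes that are large in terms of $\eps$. If $V\subseteq\F_q$ is an $\F_p$-subspace with $|V|=q^\alpha$, and $\Gamma\subseteq\F_q^*$ is a subgroup with $|\Gamma|=q^\beta$, then
\[
|V\cap\Gamma|\le q^{\alpha\beta+\eps}.
\]
\end{cor}

For comparison, in a prime field the divisor bound gives $|[1,p^\alpha]\cap\Gamma|\le|\Gamma|^{\alpha}p^{o(1)}$ when $1/\alpha$ is an integer; see~\cite{KS} for estimates of this kind. Corollary~\ref{cor:subgroup} gives the same exponent for every subspace.

\subsection{Notation}

For a non-zero polynomial $f$, we write $\ord_xf$ for the least degree of a monomial in $f(x+z)$. For a variety $Y$, we write $\Omega(Y)$ for its function field, $\deg Y$ for the degree of its projective closure, and $\mult_xY$ for its Hilbert--Samuel multiplicity at $x$. We set $\mult_xY=0$ if $x\notin Y$.

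\section{Arithmetic combinatorics and algebraic geometry}\label{sec:prelim}

We use the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao.

\begin{theorem}[{\cite[Theorem~1.1]{GGMT2}}]\label{thm:PFR}
For every prime $p$ there is a constant $C_p$ such that the following holds. If $S$ is a finite non-empty subset of an $\F_p$-vector space and $|S+S|\le K|S|$, then $S$ is covered by at most $(2K)^{C_p}$ cosets of a subspace of cardinality at most $|S|$.
\end{theorem}

We also use B\'ezout's theorem with multiplicities.

\begin{lemma}\label{lem:bezout}
Let $Y$ be a variety. Then $1\le\mult_xY\le\deg Y$ for all $x\in Y$.

Let $f$ be a polynomial that does not vanish identically on $Y$, and let $Z_1,\dots,Z_J$ be the irreducible components of $Y\cap\{f=0\}$, where $J\ge0$. Each $Z_j$ has dimension $\dim Y-1$, and there are positive integers $n_j$ such that
\begin{align}
\sum_jn_j\deg Z_j&\le\deg f\cdot\deg Y,\label{eq:bez1}\\
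\sum_jn_j\mult_xZ_j&\ge\ord_xf\cdot\mult_xY\qquad\text{for all }x.\label{eq:bez2}
\end{align}
\end{lemma}

Here $n_j$ is the intersection multiplicity along $Z_j$. Inequality \eqref{eq:bez1} is \cite[Theorem~I.7.7]{Hart} with the components at infinity omitted. Inequality \eqref{eq:bez2} follows from \cite[Theorems~14.7 and~14.9]{Mat}, applied to the local ring of $Y$ at $x$. See also \cite[Section~12.4]{Fulton}.

\begin{lemma}\label{lem:val}
If $g_1,\dots,g_r\in\Omega(Y)$ are algebraically independent over $\Omega$, then there is a valuation $\nu$ on $\Omega(Y)$, trivial on $\Omega$ and with values in an ordered abelian group, such that $\nu(g_1),\dots,\nu(g_r)$ are linearly independent over $\Z$.
\end{lemma}

\begin{proof}
Send a non-zero polynomial in $g_1,\dots,g_r$ to the lexicographically least exponent vector occurring in it. This defines a valuation on $\Omega(g_1,\dots,g_r)$. Every valuation extends to any larger field~\cite[Chapter~XII, Section~4]{Lang}.
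\end{proof}

\section{Proof of Theorem B}\label{sec:B}

Let $X\subseteq V\setminus\{0\}$ be non-empty. The \emph{weight} of a variety $Y$ is
\[
w(Y)=\sum_{x\in X}\mult_xY .
\]
We first find a variety of large weight that carries a spread measure. We then show that large weight forces $r_n(Y)$ to be large.

\begin{lemma}\label{lem:spread}
For every $R\ge1$ there is a variety $Y$ such that
\begin{equation}\label{eq:lower}
w(Y)\ge\tfrac12|X|R^{\dim Y-d}\deg Y
\end{equation}
and the measure $\mu(x)=\mult_xY/w(Y)$ on $X\cap Y$ is $(R/2)$-spread on $Y$.
\end{lemma}

\begin{proof}
Let
\[
S=\sup_Z\frac{w(Z)}{R^{\dim Z}\deg Z},
\]
where $Z$ ranges over all varieties. Lemma~\ref{lem:bezout} gives $S\le|X|$, and the choice $Z=\Omega^d$ gives $S\ge|X|R^{-d}$. Choose $Y$ with
\[
w(Y)\ge\tfrac12SR^{\dim Y}\deg Y .
\]
Then \eqref{eq:lower} holds.

Suppose that $f$ does not vanish identically on $Y$, and take $Z_j$ and $n_j$ from Lemma~\ref{lem:bezout}. By \eqref{eq:bez2}, the definition of $S$, and \eqref{eq:bez1},
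\[
\sum_{x\in X}\mult_xY\cdot\ord_xf\le\sum_jn_jw(Z_j)
\le SR^{\dim Y-1}\deg f\cdot\deg Y\le\frac{2\deg f}{R}\,w(Y).
\]
Dividing by $w(Y)$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:upper}
Suppose that $n\mid m$ and $|X\cap x\F_{p^n}|\le M$ for all $x\in\F_q$. Then every variety $Y$ that meets $X$ satisfies
\[
w(Y)\le M(p+1)^{r_n(Y)}\deg Y .
\]
\end{lemma}

\begin{proof}
We use induction on $\dim Y$. Put $\pi_i=\ell_{i+n}/\ell_i$ and $\pi=(\pi_i)_{i\in\Z/m\Z}$. Then $r_n(Y)$ is the dimension of the closure $\overline{\pi(Y)}$ of the image of $Y$ under the rational map $\pi$. By \eqref{eq:frob}, the equations
\begin{equation}\label{eq:pi}
\pi_{i+1}=\pi_i^p\qquad(i\in\Z/m\Z)
\end{equation}
hold at every point of $X$.

Suppose first that all the equations \eqref{eq:pi} hold identically on $Y$. This includes the case $\dim Y=0$. Then $\pi_0^q=\pi_0$ in $\Omega(Y)$, so $\pi_0$ is constant on $Y$. Thus $x^{p^n-1}$ is constant on $X\cap Y$, and $X\cap Y$ lies in a dilate of $\F_{p^n}$. Hence
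\[
w(Y)\le|X\cap Y|\deg Y\le M\deg Y .
\]

Otherwise \eqref{eq:pi} fails on $Y$ for some $i$. The polynomial
\[
f=\ell_{i+n+1}\,\ell_i^{\,p}-\ell_{i+1}\,\ell_{i+n}^{\,p}
\]
then has degree $p+1$, vanishes on $X$, and does not vanish identically on $Y$. Apply Lemma~\ref{lem:bezout}. If a component $Z_j$ meets $X$, then it is admissible, and $\pi$ maps it into the part of $\overline{\pi(Y)}$ on which the $i$th equation in \eqref{eq:pi} holds. That part is a proper closed subset of the irreducible set $\overline{\pi(Y)}$. So $r_n(Z_j)\le r_n(Y)-1$. The other components have weight zero. By \eqref{eq:bez2}, the induction hypothesis, and \eqref{eq:bez1},
\[
w(Y)\le\sum_jn_jw(Z_j)\le M(p+1)^{r_n(Y)-1}\sum_jn_j\deg Z_j\le M(p+1)^{r_n(Y)}\deg Y .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $Y$ and $\mu$ from Lemma~\ref{lem:spread}. The variety $Y$ has positive weight, so it meets $X$ and is admissible. Put $r=r_n(Y)$. Since $r\le\dim Y$ and $R\ge1$, inequality \eqref{eq:lower} and Lemma~\ref{lem:upper} give
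\[
|X|\le2MR^{d}\Bigl(\frac{p+1}{R}\Bigr)^{r}.
\]
As $(p+1)/R>1$, comparison with \eqref{eq:size} gives $r\ge s$.
\end{proof}

\section{Proof of Theorem C}\label{sec:C}

Identify $\Q^m$ with the ring $\Q[T]/(T^m-1)$, so that the standard basis vectors are the powers $T^i$ and multiplication by $T$ is the cyclic shift. For $\lambda\in\Z^m$, write $\ell^\lambda=\prod_i\ell_i^{\lambda_i}$. For an admissible variety $Y$ and a subspace $W\subseteq\Q^m$, let $E_Y(W)$ be the subfield of $\Omega(Y)$ generated over $\Omega$ by
\[
\{\ell^\lambda:\lambda\in W\cap\Z^m\},
\]
and let $\rho_Y(W)$ be its transcendence degree over $\Omega$.

Replacing $W\cap\Z^m$ by a subgroup of finite index does not change the transcendence degree. This has two consequences. First, if $n\mid m$ and $(T^n-1)$ is the ideal generated by $T^n-1$, then
\begin{equation}\label{eq:rn}
\rho_Y\bigl((T^n-1)\bigr)=r_n(Y).
\end{equation}
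Second, $E_Y(W+W')$ is algebraic over the compositum of $E_Y(W)$ and $E_Y(W')$. Both of these fields contain $E_Y(W\cap W')$, so
\begin{equation}\label{eq:submod}
\rho_Y(W+W')+\rho_Y(W\cap W')\le\rho_Y(W)+\rho_Y(W').
\end{equation}

Since $\sigma\ell_i=\ell_{i+1}$, the conjugates of $Y$ are admissible. The automorphism $\sigma$ induces a field isomorphism $\Omega(Y)\to\Omega(\sigma Y)$ that maps $\Omega$ onto itself and $\ell^\lambda$ to $\ell^{T\lambda}$. Therefore
\begin{equation}\label{eq:shift}
\rho_{\sigma^iY}(W)=\rho_Y(T^{-i}W).
\end{equation}

\subsection{An averaging argument}

\begin{lemma}\label{lem:average}
Let $N,s>0$, and let $Y$ be an admissible variety with $r_{n(N)}(Y)\ge s$. For every subspace $W\subseteq\Q^m$ of codimension $c$, some conjugate $Y'$ of $Y$ satisfies
\[
\rho_{Y'}(W)\ge s\Bigl(1-\frac cN\Bigr).
\]
\end{lemma}

\begin{proof}
For a subspace $U\subseteq\Q^m$, put
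\[
\Psi(U)=\frac1m\sum_{i=0}^{m-1}\rho_Y(T^iU)+\frac sN\operatorname{codim}U .
\]
By \eqref{eq:shift}, it suffices to show that $\Psi(U)\ge s$ for all $U$.

The function $\Psi$ takes finitely many values, so it has a minimiser $U_1$. By \eqref{eq:submod},
\[
\Psi(U+U')+\Psi(U\cap U')\le\Psi(U)+\Psi(U'),
\]
so the intersection of two minimisers is a minimiser. Also $\Psi(TU)=\Psi(U)$. It follows that $U_0=\bigcap_iT^iU_1$ is a minimiser.

The subspace $U_0$ is invariant under $T$, so it is the ideal generated by a monic divisor $g\in\Q[T]$ of $T^m-1$. Its codimension is $\deg g$, and
\[
\Psi(U_0)=\rho_Y(U_0)+\frac sN\deg g .
\]
If $\deg g\ge N$, then $\Psi(U_0)\ge s$. If $\deg g<N$, then $g$ is a product of distinct cyclotomic polynomials whose indices $r$ satisfy $r\mid m$ and $\varphi(r)<N$. Each such $r$ divides $n(N)$, so $g$ divides $T^{n(N)}-1$. Hence $U_0$ contains the ideal $(T^{n(N)}-1)$, and \eqref{eq:rn} gives $\Psi(U_0)\ge r_{n(N)}(Y)\ge s$.
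\end{proof}

\subsection{Choosing the conjugates}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We construct conjugates $Y_j$, valuations $\nu_j$ on $\Omega(Y_j)$, and subspaces
\[
\Q^m=W_0\supseteq W_1\supseteq\dots\supseteq W_k .
\]
Write $c_j$ for the codimension of $W_j$.

Given $W_{j-1}$, use Lemma~\ref{lem:average} to choose a conjugate $Y_j$ with
\[
\rho_j:=\rho_{Y_j}(W_{j-1})\ge s\Bigl(1-\frac{c_{j-1}}N\Bigr).
\]
There are $\rho_j$ vectors $\lambda\in W_{j-1}\cap\Z^m$ for which the functions $\ell^\lambda$ are algebraically independent on $Y_j$. Let $\nu_j$ be the valuation that Lemma~\ref{lem:val} provides for these functions, and let $G_j$ be its value group. The homomorphism $\lambda\mapsto\nu_j(\ell^\lambda)$ extends to a linear map $\Q^m\to G_j\otimes\Q$, whose restriction to $W_{j-1}$ has rank at least $\rho_j$. Let $W_j$ be the kernel of this restriction. Then
\[
c_j\ge c_{j-1}+s\Bigl(1-\frac{c_{j-1}}N\Bigr).
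\]
If $s>N$, then $c_k\ge c_1>N$. If $s\le N$, then $N-c_j\le(1-s/N)(N-c_{j-1})$, so $N-c_k\le N(1-s/N)^k$. In both cases
\[
c_k\ge N(1-e^{-ks/N}).
\]

Choose $I\subseteq\Z/m\Z$ such that the vectors $T^i$ with $i\in I$ form a basis of $\Q^m/W_k$. Then $|I|=c_k$, and the map
\[
\lambda\longmapsto\bigl(\nu_1(\ell^\lambda),\dots,\nu_k(\ell^\lambda)\bigr)
\]
is injective on the integer vectors supported on $I$.

Let $P$ be a non-zero polynomial over $\Omega$ in variables indexed by $I$, with coefficients $P_\lambda$. We must show that $P((L_i)_{i\in I})$ does not vanish identically on $Y_1\times\dots\times Y_k$. The coordinate ring of this product is the tensor product over $\Omega$ of the coordinate rings $\Omega[Y_j]$, and the function in question is
\begin{equation}\label{eq:tensor}
\sum_\lambda P_\lambda\ \ell^\lambda\otimes\dots\otimes\ell^\lambda .
\end{equation}
Among the $\lambda$ with $P_\lambda\ne0$, let $\kappa$ be the one whose tuple of valuations is lexicographically least. For each $j$, the set
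\[
\{g\in\Omega[Y_j]:\nu_j(g)>\nu_j(\ell^\kappa)\}
\]
is an $\Omega$-subspace that does not contain $\ell^\kappa$. Choose a linear functional $\phi_j$ on $\Omega[Y_j]$ that vanishes on this subspace and has $\phi_j(\ell^\kappa)=1$.

Every other $\lambda$ with $P_\lambda\neq0$ has $\nu_j(\ell^\lambda)>\nu_j(\ell^\kappa)$ for some $j$. So $\phi_1\otimes\dots\otimes\phi_k$ sends \eqref{eq:tensor} to $P_\kappa\ne0$, and \eqref{eq:tensor} is non-zero.
\end{proof}

\section{Proof of Theorem D}\label{sec:D}

We first show that spread measures behave well under Cartesian products. The argument follows the proof of the Schwartz--Zippel lemma with multiplicities in~\cite{DKSS}.

\begin{lemma}\label{lem:product}
Suppose that $\mu_j$ is $R$-spread on a variety $Y_j$ for $1\le j\le k$. Let $f(z^{(1)},\dots,z^{(k)})$ be a polynomial of degree at most $D$ in each block of variables $z^{(j)}$. If $f$ does not vanish identically on $Y_1\times\dots\times Y_k$, then
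\[
\sum_{x_1,\dots,x_k}\mu_1(x_1)\cdots\mu_k(x_k)\ord_{(x_1,\dots,x_k)}f\le\frac{kD}{R}.
\]
\end{lemma}

\begin{proof}
The case $k=1$ is the definition, and we use induction on $k$. Write $z=z^{(1)}$, and write $z'$ for the remaining variables. Put $Y'=Y_2\times\dots\times Y_k$ and $\mu'=\mu_2\times\dots\times\mu_k$.

For $x$ in the support of $\mu_1$, expand
\[
f(z,z')=\sum_\alpha f_{x,\alpha}(z')\,(z-x)^\alpha .
\]
Among the multi-indices $\alpha$ for which $f_{x,\alpha}$ does not vanish identically on $Y'$, choose one with $|\alpha|$ least. Put $a(x)=|\alpha|$ and $g_x=f_{x,\alpha}$. The expansion shows that
\[
\ord_{(x,x')}f\le a(x)+\ord_{x'}g_x
\]
for every $x'$. By the induction hypothesis, the average of $\ord_{x'}g_x$ with respect to $\mu'$ is at most $(k-1)D/R$.

Now fix $y'\in Y'$ such that $f(\,\cdot\,,y')$ does not vanish identically on $Y_1$. The minimality of $a(x)$ gives $\ord_xf(\,\cdot\,,y')\ge a(x)$. Since $\mu_1$ is $R$-spread on $Y_1$, the average of $a(x)$ with respect to $\mu_1$ is at most $D/R$. Adding the two bounds proves the lemma.
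\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Decreasing $d$ preserves \eqref{eq:size}, so we may assume that $X$ lies in a subspace $V$ of dimension exactly $d$. Theorem~\ref{thm:B}, with $n=n(N)$, gives an admissible variety $Y$ with $r_{n(N)}(Y)\ge s$ and a measure $\mu$ on $X\cap Y$ that is $(R/2)$-spread on $Y$.

The automorphism $\sigma$ preserves the degree of a polynomial and its order at each point of $\F_p^d$. As $\mu$ is supported in $\F_p^d$, it is $(R/2)$-spread on every conjugate of $Y$.

Take $Y_1,\dots,Y_k$ and $I$ from Theorem~\ref{thm:C}. Put $u=|I|\ge1$ and $L=(L_i)_{i\in I}$. By \eqref{eq:frob},
\[
L_i(x_1,\dots,x_k)=(x_1\cdots x_k)^{p^i}\qquad\text{for }x_1,\dots,x_k\in X .
\]
Hence the set $Q=L(X\times\dots\times X)\subseteq\Omega^I$ has exactly $|X^{(k)}|$ elements.

Fix $\tau>|Q|^{1/u}$. For a large enough integer $E$ we have
\[
\binom{\lfloor\tau E\rfloor+u}{u}>|Q|\binom{E+u-1}{u}.
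\]
So there is a non-zero polynomial $P$ in $u$ variables, of degree at most $\tau E$, that vanishes to order at least $E$ at every point of $Q$.

Let $f=P\circ L$. It has degree at most $\tau E$ in each block of variables, and it vanishes to order at least $E$ at every point of $X\times\dots\times X$. By Theorem~\ref{thm:C}, it does not vanish identically on $Y_1\times\dots\times Y_k$. Lemma~\ref{lem:product}, with every $\mu_j$ equal to $\mu$, gives
\[
E\le\frac{2k\tau E}{R}.
\]
Thus $\tau\ge R/(2k)$ for every $\tau>|Q|^{1/u}$, and so $|X^{(k)}|\ge(R/(2k))^u$. The theorem follows because $R\ge2k$ and $u\ge N(1-e^{-ks/N})$.
\end{proof}

\section{Proof of Theorems A and E}\label{sec:AE}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Choose $0<\eta<\gamma/4$ so small that
\begin{equation}\label{eq:eta}
(1-\eta)(\gamma-4\eta)B>ab .
\end{equation}
Choose an integer $k$ with $e^{-k\eta/(2B)}\le\eta$, and put $p_0=(2k)^{a/\eta}$. Given $p\ge p_0$, let $J=\lceil aC_p/\eta\rceil$ and $h=2^J$. Write $|A|=p^t$, so that $N=Bt$.

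We first pass to a subspace. We have
\[
\prod_{j=0}^{J-1}\frac{|2^{j+1}A|}{|2^jA|}=\frac{|hA|}{|A|}\le|A|^a .
\]
So for some $j<J$, the iterated sumset $S=2^jA$ satisfies $|S+S|\le|A|^{a/J}|S|$. By Theorem~\ref{thm:PFR}, $S$ is covered by at most $2^{C_p}|A|^\eta$ cosets of a subspace $H$ with $|H|\le|S|\le|A|^a$. Since $S$ contains a translate of $A$, the set $A$ is covered by the same number of cosets. Let $X$ be the largest intersection of $A\setminus\{0\}$ with a coset of $H$. Then
\[
|X|\ge2^{-C_p-1}|A|^{1-\eta},
\]
and $X$ lies in a subspace of dimension at most $d=at+1$.

Suppose, for a contradiction, that $|A\cap xF_N|\le|A|^{1-\gamma}$ for all $x$. We apply Theorem~\ref{thm:D} with
\[
M=|A|^{1-\gamma},\qquad R=p^{(\gamma-3\eta)/a},\qquad s=\frac{\eta t}2 .
\]
We have $2k\le p^{\eta/a}\le R\le p$. Since $R^d\le p|A|^{\gamma-3\eta}$ and $(p+1)^s\le p^{2s}=|A|^\eta$,
\[
2MR^{d-s}(p+1)^s\le2p|A|^{1-2\eta}.
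\]
This is at most $|X|$ if $C$ is large enough, so \eqref{eq:size} holds. Moreover, $R/(2k)\ge p^{(\gamma-4\eta)/a}$ and $e^{-ks/N}\le\eta$. By Theorem~\ref{thm:D} and \eqref{eq:eta},
\[
|A^{(k)}|\ge|X^{(k)}|\ge|A|^{(1-\eta)(\gamma-4\eta)B/a}>|A|^b,
\]
which contradicts the hypothesis.

Finally, let $m$ be a prime power. We may assume that $C$ is so large that $N>1$. The divisors of $m$ form a chain, so $n=n(N)$ itself satisfies $\varphi(n)<N$. Hence $n\le2\varphi(n)<2N$, and $|F_N|<|A|^{2B}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $0<\gamma<1$ and $B$ with $ab/\gamma<B<ab/(1-\eps)$, and take $k$, $p_0$, $h$, and $C$ from Theorem~\ref{thm:E}. The upper bound on $|A|$ gives
\[
N=B\log_p|A|\le\frac{(1-\eps)B}{ab}\,m ,
\]
where the coefficient of $m$ is less than $1$. Since $p^m\ge|A|\ge C$, we may enlarge $C$ to ensure both $N\le m-1$ and $|A|^{1-\gamma}\ge p$.

As $m$ is prime, $F_N=\F_p$. Therefore $|A\cap xF_N|\le p\le|A|^{1-\gamma}$ for all $x$. By Theorem~\ref{thm:E}, the inequalities $|hA|\le|A|^a$ and $|A^{(k)}|\le|A|^b$ cannot both hold.
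\end{proof}

The bounds in the second remark after Theorem~\ref{thm:A} come from the choices $a=b$, $\gamma=1/2$, $\eta=1/20$, and $B=4b^2$.

\section{Proof of Theorem F and the corollaries}\label{sec:F}

In this section $m$ is prime. We always apply Theorem~\ref{thm:D} with $N=m-1$ and $M=p$, which is permitted because $F_{m-1}=\F_p$.

\begin{proof}[Proof of Theorem~\ref{thm:F}]
We may assume that $|A|=p^t\ge2$. By Theorem~\ref{thm:PFR}, there is a set $X\subseteq A\setminus\{0\}$ with $|X|\ge\frac12(2K)^{-C_p}|A|$ that lies in a subspace of dimension at most $d=t+1$.

Put $\eta=\eps/3$ and $R=p^{1-\eta}$. For large $p$ we have
\[
2k\le p^\eta\le R\qquad\text{and}\qquad\Bigl(\frac{p+1}R\Bigr)^{1-\eta}\le\frac pR .
\]
Let
\[
u=\log_2\bigl(4p^2(2K)^{C_p}\bigr),\qquad s=\max\{0,(1-\eta)t-u\}.
\]
Since $(p+1)/R\ge2$, if $s>0$ then
\[
2pR^{t+1}\Bigl(\frac{p+1}R\Bigr)^s\le2p^2R^t\Bigl(\frac pR\Bigr)^t2^{-u}=\tfrac12(2K)^{-C_p}|A|\le|X| .
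\]
Write $\Phi(x,y)=x(1-e^{-y/x})$. Theorem~\ref{thm:D} gives
\[
|A^{(k)}|\ge p^{(1-2\eta)\Phi(m-1,\,ks)},
\]
and this inequality is trivial when $s=0$.

For $x>0$ and $y\ge0$, both partial derivatives of $\Phi$ lie in $[0,1]$. Also, $\Phi$ is concave in $y$ and vanishes at $y=0$. Hence
\[
\Phi(m-1,ks)\ge\Phi\bigl(m,(1-\eta)kt\bigr)-1-ku\ge(1-\eta)\,m\,(1-e^{-k\alpha})-1-ku .
\]
We have $(1-2\eta)(1-\eta)\ge1-\eps$, and $p^{1+ku}\le(2K)^C$ for some $C$ depending only on $p$ and $k$. This proves the first bound. The second follows because $1-e^{-y}\ge(1-\eps)y$ for $0\le y\le\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prodsums}]
Take $p_0$ and $C$ from Theorem~\ref{thm:F}, applied with $\eps/2$. Let $J=\lceil2C/\eps\rceil$ and $h=2^J$. Since $|hA|\le q$, there is a $j<J$ with $|2^{j+1}A|\le q^{1/J}|2^jA|$. The set $hA$ contains a translate $S$ of $2^jA$, and this translate satisfies $|S|\ge q^\alpha$ and $|S+S|\le q^{1/J}|S|$. Theorem~\ref{thm:F} gives
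\[
|(hA)^{(k)}|\ge|S^{(k)}|\ge2^{-C}q^{-\eps/2}\,q^{(1-\eps/2)(1-e^{-k\alpha})}\ge2^{-C}q^{1-e^{-k\alpha}-\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subgroup}]
If $\beta\ge1-\eps$, the bound $|V\cap\Gamma|\le|V|$ suffices. So assume that $\beta<1-\eps$, and suppose that $X=V\cap\Gamma$ has more than $q^{\alpha\beta+\eps}$ elements.

Choose $k$ with $e^{-k\eps/8}\le\eps/16$. We may assume that $p^{\eps/4}\ge2k$ and $m\ge16/\eps$. Put
\[
d=\alpha m,\qquad R=p^{\beta+\eps/2},\qquad s=\frac{\eps m}8 .
\]
Then $2k\le R\le p$, and
\[
2pR^{d-s}(p+1)^s\le p^2q^{\alpha\beta+3\eps/4}\le|X| .
\]
We also have $(m-1)(1-e^{-ks/(m-1)})\ge(1-\eps/8)m$. Since $X^{(k)}\subseteq\Gamma$, Theorem~\ref{thm:D} gives
\[
q^\beta\ge|X^{(k)}|\ge q^{(\beta+\eps/4)(1-\eps/8)}\ge q^{\beta+\eps/8},
\]
a contradiction.
\end{proof}

\end{document}
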